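# Gapped Frustration-Free Spin Chains and Matrix Product States

Claude

*Autonomous unpublished manuscript*

**Abstract.** A unique gapped ground state of a translation invariant, finite range, frustration-free spin chain is shown to be exactly a matrix product state of finite bond dimension. This holds both on the infinite chain and on rings, and is a converse to the parent Hamiltonian theorem of Fannes, Nachtergaele and Werner. Nothing is assumed about the ground state degeneracy or the gap on open intervals. If uniqueness on rings is weakened to bounded degeneracy, at least one ground state is still a periodic matrix product state. An explicit gapped chain with three ground states shows that the others need not be.

## 0. Introduction

Matrix product states enter the theory of spin chains in two ways. They approximate the ground states of gapped Hamiltonians [Has], and they are exact ground states of special Hamiltonians. The second fact is due to Fannes, Nachtergaele and Werner [FNW1], [FNW2]: every pure translation invariant matrix product state is the unique gapped ground state of a finite range Hamiltonian which is *frustration-free*, meaning that the state minimizes each interaction term separately.

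Here we take up the converse question. Does every gapped frustration-free chain have an exact matrix product ground state? Matsui [Mat1], [Mat2] obtained this conclusion when the ground state degeneracy on open intervals is bounded. That hypothesis directly bounds the ranks of the reduced density matrices, and so supplies the finite dimensionality in advance. Whether finite dimensionality is a *consequence* of the gap has, to our knowledge, remained open. We show that it is when the ground state is unique, and that it can fail when there are three ground states.

## 1. Main Results

Let $\mathcal A=\bigotimes_{\mathbb Z}M_d$, $d\ge2$, and let $\tau$ be the right shift. Write $\mathcal A_\Lambda$ for the subalgebra on $\Lambda\subseteq\mathbb Z$ and $\mathcal A_{\rm loc}$ for the local elements. Put $\mathcal A_L=\mathcal A_{(-\infty,0]}$ and $\mathcal A_R=\mathcal A_{[1,\infty)}$. A state is *invariant* if it is fixed by $\tau$, and *periodic* if it is fixed by some $\tau^p$, $p\ge1$.

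An *interaction* is a positive element $h\in\mathcal A_{[1,r]}$, $r\ge2$, and we put $h_j=\tau^j(h)$. A state $\omega$ is *frustration-free* if $\omega(h_j)=0$ for all $j$. Such a state is *gapped* if there is a $\gamma>0$ with
$$
\sum_j\omega(a^*h_ja)\ge\gamma\left(\omega(a^*a)-|\omega(a)|^2\right),\qquad a\in\mathcal A_{\rm loc}.\tag{1.1}
$$
This is the usual requirement that $0$ be a simple isolated eigenvalue of the Hamiltonian in the GNS representation.

For words $I,J\in\{1,\dots,d\}^n$, let $e_{IJ}=|I\rangle\langle J|\in\mathcal A_{[1,n]}$. An invariant state $\omega$ is a *matrix product state* if there are $D<\infty$, matrices $V_1,\dots,V_d\in M_D$ and a density matrix $\rho\in M_D$ such that
$$
\sum_iV_iV_i^*=1,\qquad\sum_iV_i^*\rho V_i=\rho,\qquad\omega(e_{IJ})=\operatorname{tr}(\rho V_IV_J^*),\tag{1.2}
$$
where $V_I=V_{i_1}\cdots V_{i_n}$. Finally, a state $\sigma$ is *subordinate* to $\omega$ if $\sigma(x)=0$ for every positive $x\in\mathcal A_{\rm loc}$ with $\omega(x)=0$.

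**Theorem 1.1.** *Let $\omega$ be an invariant gapped frustration-free state for $h$. The following conditions are equivalent:*

1. *$\omega$ is a matrix product state.*
2. *For some interaction, $\omega$ is the only invariant frustration-free state.*
3. *No invariant state other than $\omega$ is subordinate to $\omega$.*

*In particular, if $h$ has only one invariant frustration-free state and this state is gapped, then it is a matrix product state.*

This is proved in Section 4. The implication (1) $\Rightarrow$ (2) is the theorem of Fannes, Nachtergaele and Werner, and (2) $\Rightarrow$ (3) is immediate. The new implication is (3) $\Rightarrow$ (1).

Uniqueness and the gap are often formulated on finite rings instead. For $n\ge r$, let $H_n\in\mathcal A_{[1,n]}$ be the sum of the $n$ cyclic translates of $h$, and let $G_n$ be the projection onto $\ker H_n$.

**Theorem 1.2.** *Assume that there are $\gamma>0$ and $q\in\mathbb N$ such that, for all large $n$,*
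$$
H_n\ge\gamma(1-G_n),\qquad1\le\operatorname{rank}G_n\le q.\tag{1.3}
$$
*Then there are $p,D\in\mathbb N$ and matrices $B_I\in M_D$, $I\in\{1,\dots,d\}^p$, such that for all large $k$*
$$
\sum_{I_1,\dots,I_k}\operatorname{tr}(B_{I_1}\cdots B_{I_k})\,|I_1\cdots I_k\rangle\tag{1.4}
$$
*is a nonzero vector in $\ker H_{kp}$. If $q=1$, one may take $p=1$. In that case a single $d$-tuple of matrices gives the ground state on every sufficiently large ring.*

The proof is in Section 5. The next result, proved in Section 6, shows that the equivalent conditions of Theorem 1.1 can fail, and that under (1.3) not all ground states need have bounded bond dimension.

**Theorem 1.3.** *There is an interaction with $d=5$ and $r=3$ such that, for all $n\ge3$,*
$$
\operatorname{rank}G_n=3,\qquad H_n\ge\tfrac8{25}(1-G_n).
$$
*The kernel of $H_n$ is spanned by two product vectors and a rotation invariant unit vector $\Omega_n$, whose Schmidt rank between the two halves of the ring is at least $\lfloor n/2\rfloor-1$. Every infinite volume limit point of the states $\Omega_n$ is an invariant gapped frustration-free state which is not a matrix product state.*

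The closest earlier result is that of Matsui ([Mat1]; see also [Mat2, Section 3]). It says that a pure invariant frustration-free state is a matrix product state provided that
$$
\sup_n\ \dim\ker\Big(\sum_{j=0}^{n-r}h_j\Big)<\infty\qquad\text{(kernels in }(\mathbb C^d)^{\otimes n}\text{)}.\tag{1.5}
$$
No gap is needed there. Ogata's characterization of gapped matrix product Hamiltonians [Oga] also assumes (1.5), as condition A1, along with a gap on open intervals, uniqueness in the bulk, and two conditions on edge states. Theorems 1.1 and 1.2 make no assumption about open intervals.

Unbounded Schmidt rank is familiar in gapped frustration-free chains with an interface, for example in the kink states of the XXZ ferromagnet [KN]. The point of Theorem 1.3 is that it occurs in a translation invariant state.

We use several known techniques.

- The passage from a shift of $\mathcal B(\mathcal H)$ to Cuntz isometries is from [Arv] and [BJP]. The compression of these isometries to the support of a state is from [BJKW] and [Mat1].
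- The detectability lemma and its light cone argument are from [AALV]. Our proof of the lemma follows [AAV].
- The device of exhibiting a rank one projection in the $C^*$-algebra generated by two commuting factors goes back to [Con].

The main new observation is that the gap puts a compact operator in the norm closure of the compressed observables. If the Schmidt rank is infinite, the transfer operator then produces a second invariant state from the Calkin algebra.

## 2. Frustration-Free States

Let $\omega$ be a frustration-free state with GNS triple $(\mathcal H,\pi,\Omega)$. We usually suppress $\pi$. Put $\mathcal D=\mathcal A_{\rm loc}\Omega$. Since $h_ja\Omega=0$ when $h_j$ and $a$ have disjoint supports, the operator $H(J)=\sum_{j\in J}h_j$ is defined on $\mathcal D$ for each $J\subseteq\mathbb Z$.

**Lemma 2.1.** *$H(J)$ is essentially self-adjoint on $\mathcal D$; denote its closure by the same symbol. If $\xi\in\mathcal H$ is annihilated by all but finitely many $h_j$, $j\in J$, then $\xi$ is in the domain of $H(J)$ and $H(J)\xi=\sum_{j\in J}h_j\xi$. Moreover,*
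$$
\ker H(J)=\bigcap_{j\in J}\ker h_j.
$$

*Proof.* We have $H(J)a\Omega=\sum_{j\in J}[h_j,a]\Omega$. If $a$ is supported in an interval of length $s$, the sum of commutators has norm at most $2\|h\|(s+r)\|a\|$ and is supported in an interval of length $s+2r$. By iteration, $\|H(J)^ma\Omega\|\le C^{m+1}m!$ for a constant $C$ depending on $a$. Nelson's analytic vector theorem gives the first assertion.

For $\xi$ as in the statement and $\eta\in\mathcal D$, we have $\langle\xi,H(J)\eta\rangle=\langle\sum_{j\in J}h_j\xi,\eta\rangle$. This gives the second assertion and one inclusion in the third. The other inclusion follows from $H(J)\ge h_j\ge0$ for $j\in J$. ∎

Suppose that $\omega$ is also invariant, and let $U$ be the unitary implementing $\tau$ and fixing $\Omega$. We recall two standard facts [BR, Section 4.3].

**(E)** If $\omega$ is *ergodic*, that is, extremal among invariant states, then the averages of $\tau^j(y)$ over intervals of length tending to infinity converge strongly to $\omega(y)1$, for each $y\in\mathcal A$.

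**(F)** If $\omega$ is a factor state, then $\tau^n(y)\to\omega(y)1$ weakly. In particular, $\omega$ is ergodic, and $U^n$ converges weakly to the projection $P_\Omega$ onto $\mathbb C\Omega$.

The invariant frustration-free states form a compact face of the set of invariant states. Hence they are the closed convex hull of the ergodic ones among them.

Put $\mathcal M_L=\pi(\mathcal A_L)''$ and $\mathcal M_R=\pi(\mathcal A_R)''$. Let $P_L\in\mathcal M_L$ and $P_R\in\mathcal M_R$ be the smallest projections in these algebras which fix $\Omega$. We need the following consequence of injectivity.

**Theorem 2.2** ([Con], [EL], [Tak]). *The map $x\otimes y\mapsto xy$ extends to a $*$-homomorphism*
$$
\Theta:\mathcal M_L\otimes_{\min}\mathcal M_R\to\mathcal B(\mathcal H).
$$
*If $\mathcal M_R$ is a factor, then $\Theta$ is isometric.*

Indeed, $\mathcal M_R$ is injective, hence semidiscrete, so multiplication with its commutant is continuous for the minimal norm. For a factor, multiplication is injective on the algebraic tensor product. It therefore defines a $C^*$-norm there, and every $C^*$-norm dominates the minimal one.

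## 3. A Compact Operator From the Gap

In this section $\omega$ is a gapped frustration-free state.

Divide $\mathbb Z$ into the blocks $\Lambda_k=[(k-1)(r-1)+1,\,k(r-1)]$. Each interval of $r$ sites lies in exactly one of the sets $\Lambda_k\cup\Lambda_{k+1}$. Let $\Pi_k$ be the projection onto the common kernel of the $r-1$ terms $h_j$ belonging to $\Lambda_k\cup\Lambda_{k+1}$.

Then $\Pi_k\Omega=\Omega$, and $\Pi_k$ commutes with $\Pi_l$ if $|k-l|\ge2$. Also $\Pi_k\in\mathcal A_L$ for $k<0$ and $\Pi_k\in\mathcal A_R$ for $k>0$. With $g=\gamma/((r-1)\|h\|)$, inequality (1.1) gives
$$
\sum_k\|(1-\Pi_k)\eta\|^2\ge g\|\eta\|^2,\qquad\eta\in\mathcal D,\ \eta\perp\Omega.\tag{3.1}
$$
Define projections $E=\prod_{k\text{ even}}\Pi_k$ and $F=\prod_{k\text{ odd}}\Pi_k$ as strong limits. They fix $\Omega$ and leave $\mathcal D$ invariant.

**Lemma 3.1** ([AALV], [AAV]). *We have $\|EF-P_\Omega\|\le(1+g/2)^{-1/2}$. Consequently $(EF)^m\to P_\Omega$ in norm, and $\omega$ is pure.*

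*Proof.* Let $\xi\in\mathcal D$ satisfy $\xi\perp\Omega$ and $F\xi=\xi$, and put $\eta=E\xi$. For odd $k$, let
$$
\xi_k=\Big(\prod_{l\text{ even},\ l<k}\Pi_l\Big)\xi.
$$
Then $\Pi_k\xi_{k-2}=\xi_{k-2}$. The vector $\eta$ is obtained from $\xi_{k+2}$ by a projection commuting with $\Pi_k$, and $\xi_{k+2}$ is an orthogonal projection of $\xi_{k-2}$. Hence
$$
\|(1-\Pi_k)\eta\|^2\le\|(1-\Pi_k)(\xi_{k+2}-\xi_{k-2})\|^2\le\|\xi_{k-2}\|^2-\|\xi_{k+2}\|^2.
$$
Sum over odd $k$. The even terms in (3.1) vanish, so
$$
g\|\eta\|^2\le2(\|\xi\|^2-\|\eta\|^2).
$$
This proves the estimate, and convergence follows from $(EF)^m-P_\Omega=(EF-P_\Omega)^m$.

In particular $P_\Omega\in\pi(\mathcal A)''$. Each $z\in\pi(\mathcal A)'$ therefore maps $\Omega$ into $\mathbb C\Omega$, and is scalar because $\Omega$ is cyclic. ∎

**Lemma 3.2.** *Put $P=P_LP_R$. There are $a_m\in\mathcal A_{\rm loc}$ such that $Pa_mP\to P_\Omega$ in norm.*

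*Proof.* We have $\Pi_kP=P$ for $k\ne0$. Let $a$ be local. If $k\neq0$ and the support of $\Pi_k$ is disjoint from that of $a$, then $\Pi_kaP=aP$. Only finitely many factors of $E$ are not of this kind, so $EaP=a'P$ for a local $a'$. The same holds for $F$.

By induction, $(EF)^mP=a_mP$ with $a_m$ local. Now use Lemma 3.1 and $P\ge P_\Omega$. ∎

The first assertion of the next proposition is the split property, which is known for general gapped chains [Mat2]. In our situation it has a short proof.

**Proposition 3.3.** *There is a factorization $\mathcal H=\mathcal H_L\otimes\mathcal H_R$, $\pi=\pi_L\otimes\pi_R$, with $\pi_L$ and $\pi_R$ irreducible representations of $\mathcal A_L$ and $\mathcal A_R$.*

*Let $\rho$ be the reduced density operator of $\Omega$ on $\mathcal H_R$, let $\mathcal K$ be the closure of its range, and put*
$$
c(x)=P_{\mathcal K}\pi_R(x)|_{\mathcal K},\qquad x\in\mathcal A_R.\tag{3.2}
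$$
*Then the norm closure of $c(\mathcal A_R)$ contains a rank one projection $f$.*

*Proof.* Since $\pi$ is irreducible, $\mathcal M_L$ and $\mathcal M_R$ are factors, and $\Theta$ is isometric. Each $Pa_mP$ is in the range of $\Theta$. By Lemma 3.2, $P_\Omega=\Theta(e)$ for a nonzero projection $e$.

For every $x\in\mathcal M_L\otimes_{\min}\mathcal M_R$ we have $exe\in\mathbb Ce$. By weak density, $e$ is a minimal projection of the factor $\mathcal M_L\mathbin{\bar\otimes}\mathcal M_R$. A tensor product of two factors is of type I only if both are. Hence $\mathcal M_R=1\otimes\mathcal B(\mathcal H_R)$ for some factorization of $\mathcal H$. Irreducibility of $\pi$ then gives $\mathcal M_L=\mathcal B(\mathcal H_L)\otimes1$.

Write the Schmidt decomposition as
$$
\Omega=\sum_k\lambda_k^{1/2}u_k\otimes v_k,\qquad\lambda_k>0.\tag{3.3}
$$
Define $Y:\mathcal K\to\mathcal H$ by $Yv=u_1\otimes v$. Then $PY=Y$, and
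$$
Y^*(ab)Y=\langle u_1,\pi_L(a)u_1\rangle\,c(b),\qquad a\in\mathcal A_L,\ b\in\mathcal A_R.
$$
Thus $Y^*a_mY\in c(\mathcal A_R)$. These operators converge in norm to $Y^*P_\Omega Y=\lambda_1|v_1\rangle\langle v_1|$. ∎

We call $\mathcal K$ the *Schmidt space* of $\omega$. Since $\omega(x)=\operatorname{tr}(\rho\,c(x))$ and $\rho$ is faithful on $\mathcal K$,
$$
x\in\mathcal A_R,\quad x\ge0,\quad\omega(x)=0\qquad\Longrightarrow\qquad c(x)=0.\tag{3.4}
$$

## 4. Cuntz Isometries and Invariant States

Now let $\omega$ be invariant, gapped and frustration-free.

**Lemma 4.1** (see [BJP, Theorem 3.1 and Lemma 5.2], [BJKW]). *There are $V_1,\dots,V_d\in\mathcal B(\mathcal K)$ with $\sum_iV_iV_i^*=1$ and $\sum_iV_i^*\rho V_i=\rho$, such that*
$$
c\big(e_{IJ}\tau^n(x)\big)=V_I\,c(x)\,V_J^*\tag{4.1}
$$
*for all $x\in\mathcal A_R$ and all words $I,J$ of length $n$.*

*Proof.* Splitting off the first site gives $\mathcal H_R=\mathbb C^d\otimes\mathcal H'$ and
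$$
\pi_R(e_{ij}\tau(x))=e_{ij}\otimes\pi'(x),
$$
where $\pi'$ is an irreducible representation of $\mathcal A_R$. By invariance, the restriction of $\omega$ to $\mathcal A_R$ is normal in both $\pi_R$ and $\pi'$. These irreducible representations are therefore equivalent.

Choose a unitary $W$ with $W\pi_R(\cdot)W^*=\pi'$, and put $S_i\xi=|i\rangle\otimes W\xi$. The $S_i$ are isometries with $\sum_iS_iS_i^*=1$, and
$$
\pi_R(e_{ij}\tau(x))=S_i\pi_R(x)S_j^*.\tag{4.2}
$$
Invariance of $\omega$ and irreducibility of $\pi_R$ give $\sum_iS_i^*\rho S_i=\rho$. It follows that $S_i^*\mathcal K\subseteq\mathcal K$. Define $V_i^*=S_i^*|_{\mathcal K}$, compress (4.2) to $\mathcal K$, and iterate. ∎

The transfer operator $\Phi(X)=\sum_iV_iXV_i^*$ is thus unital and completely positive on $\mathcal B(\mathcal K)$, and $c\circ\tau=\Phi\circ c$. We treat finite and infinite dimensional $\mathcal K$ in turn.

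**Lemma 4.2.** *If $\dim\mathcal K<\infty$, then $\omega$ is a matrix product state. Moreover, the vectors*
$$
\Psi_n=\sum_{|I|=n}\overline{\operatorname{tr}V_I}\,|I\rangle
$$
*lie in $\ker H_n$, and $\|\Psi_n\|\to1$.*

*Proof.* Formula (1.2) follows from (4.1) with $x=1$.

Let $v=\sum_{|I|=r}v_I|I\rangle$ be an eigenvector of $h$ with nonzero eigenvalue. By (3.4) and (4.1),
$$
0=c(|v\rangle\langle v|)=\Big(\sum_Iv_IV_I\Big)\Big(\sum_Iv_IV_I\Big)^*.
$$
Hence $\sum_Iv_IV_I=0$, and so $h\Psi_n=0$. Since $\Psi_n$ is rotation invariant, $H_n\Psi_n=0$.

The space $c(\mathcal A_R)$ is weakly dense in $\mathcal B(\mathcal K)$, hence equal to it. By (F), $\Phi^n(X)\to\operatorname{tr}(\rho X)1$ for every $X$. Finally, $\|\Psi_n\|^2=\sum_I|\operatorname{tr}V_I|^2$ is the trace of the linear map $\Phi^n$, and so tends to $1$. ∎

**Lemma 4.3.** *If $\dim\mathcal K=\infty$, there is an invariant state $\sigma\ne\omega$ subordinate to $\omega$. It has the following further property: if $x\in\mathcal A_R$ is self-adjoint and $c(x)$ is positive modulo compact operators, then*
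$$
\sigma(ax)\ge0\qquad\text{for all positive }a\in\mathcal A_L.\tag{4.3}
$$

*Proof.* The states of $\mathcal B(\mathcal K)$ which vanish on compact operators form a nonempty compact convex set. Since $\Phi$ has only $d$ summands, it maps compact operators to compact operators. Composition with $\Phi$ therefore preserves this set, and has a fixed point $\psi$ there.

The state $\psi\circ c$ of $\mathcal A_R$ is invariant under the one-sided shift, so it extends uniquely to an invariant state $\sigma$ of $\mathcal A$. By (3.4), $\sigma$ is subordinate to $\omega$.

By Proposition 3.3, choose $x_m\in\mathcal A_R$ with $c(x_m)\to f$ in norm. Then
$$
\sigma(x_m)\to\psi(f)=0,\qquad\omega(x_m)\to\operatorname{tr}(\rho f)>0.
$$
Thus $\sigma\ne\omega$.

It suffices to prove (4.3) for $a\in\mathcal A_{[1-n,0]}$. Write $\tau^n(a)=\sum a_{IJ}e_{IJ}$, where $[a_{IJ}]$ is a positive matrix. Then
$$
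\sigma(ax)=\psi\Big(\sum_{I,J}a_{IJ}V_Ic(x)V_J^*\Big),
$$
and the argument of $\psi$ is positive modulo compact operators. ∎

*Proof of Theorem 1.1.* By Lemma 3.1, $\omega$ is pure. Every pure matrix product state is the only frustration-free state of some interaction ([FNW1, Section 5], [FNW2]), so (1) $\Rightarrow$ (2).

A state subordinate to $\omega$ is frustration-free for every interaction for which $\omega$ is. This gives (2) $\Rightarrow$ (3).

If (3) holds, then $\dim\mathcal K<\infty$ by Lemma 4.3, and (1) follows from Lemma 4.2. ∎

Property (4.3) lets us compare several ground states with one another.

**Proposition 4.4.** *Let $\omega_1,\dots,\omega_m$, $m\ge1$, be distinct invariant gapped frustration-free states whose convex hull contains every invariant frustration-free state. Then at least one of them has a finite dimensional Schmidt space.*

*Proof.* Let $c_k$ be the map (3.2) for $\omega_k$. Order the seminorms $x\mapsto\|c_k(x)\|$ on the self-adjoint part of $\mathcal A_R$ pointwise, and choose $i$ such that the seminorm of $\omega_i$ is minimal.

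Suppose that the Schmidt space of $\omega_i$ is infinite dimensional, and let $\sigma$ be given by Lemma 4.3. It is frustration-free, so $\sigma=\sum_kw_k\omega_k$ is a convex combination. Fix $l$ with $w_l>0$.

We first show that (4.3) holds with $\omega_l$ in place of $\sigma$. Choose a self-adjoint local $y$ for which the numbers $\omega_k(y)$ are distinct, and a bounded continuous function $\phi\ge0$ with $\phi(\omega_k(y))=\delta_{kl}$. Put
$$
b_n=\phi\Big(\frac1n\sum_{j=n+1}^{2n}\tau^{-j}(y)\Big).
$$
By (E), $b_n\to\delta_{kl}1$ strongly in the representation of $\omega_k$. Let $a\in\mathcal A_L$ be positive and local. For large $n$, the element $b_n$ lies in $\mathcal A_L$ and commutes with $a$. If $x$ is self-adjoint and $c_i(x)$ is positive modulo compact operators, we obtain
$$
0\le\sigma(b_nax)\to w_l\,\omega_l(ax).
$$

Now work in the representation of $\omega_l$. By Kaplansky's density theorem,
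$$
\langle\Omega,(X\otimes\pi_R(x))\Omega\rangle\ge0
$$
for every positive $X\in\mathcal B(\mathcal H_L)$. Take $X$ of rank one and use (3.3). It follows that $\langle v,\pi_R(x)v\rangle\ge0$ for every finite linear combination $v$ of the Schmidt vectors. Thus $c_l(x)\ge0$.

Apply this to $s1\pm x$, where $x$ is any self-adjoint element of $\mathcal A_R$ and $s$ is the essential norm of $c_i(x)$. We get
$$
\|c_l(x)\|\le\|c_i(x)\|_{\rm ess}\le\|c_i(x)\|.
$$
By Proposition 3.3, there is a self-adjoint $x$ such that $c_i(x)$ is at distance less than $1/2$ from a rank one projection. For this $x$ the last inequality is strict, contradicting the choice of $i$. ∎

## 5. Periodic Boundary Conditions

Hypothesis (1.3) concerns rings only, and a frustration-free state on $\mathbb Z$ need not obviously come from a ring. We first show that every ergodic one can be closed into a ring at arbitrarily small *total* energy. This step uses no gap.

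For $y\in\mathcal A_{\rm loc}$, put $\bar y_n=\frac1n\sum_j\tau^j(y)$, where the sum is over those $j$ which translate a fixed interval supporting $y$ into $[1,n]$.

**Lemma 5.1.** *Let $\sigma$ be an ergodic frustration-free state, and let $\epsilon>0$. There are an infinite set $\mathcal N\subseteq\mathbb N$ and states $\varphi_n$ of $\mathcal A_{[1,n]}$, $n\in\mathcal N$, such that $\varphi_n(H_n)<2\epsilon$ and*
$$
\lim_{n\in\mathcal N}\varphi_n\big((\bar y_n-\sigma(y))^2\big)=0\qquad\text{for all self-adjoint }y\in\mathcal A_{\rm loc}.\tag{5.1}
$$
*If $\sigma$ is a factor state, $\mathcal N$ may be taken to contain all large $n$.*

*Proof.* We work in the GNS representation of $\sigma$. Let $J_L=\{j\le-r\}$ and $J_R=\{j\ge0\}$. Write the sum of the terms crossing the cut as
$$
\kappa=\sum_{-r<j<0}h_j=\sum_s\kappa_s'\kappa_s'',\qquad\kappa_s'\in\mathcal A_{[2-r,0]},\quad\kappa_s''\in\mathcal A_{[1,r-1]}.
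$$
On $\mathcal H\otimes\mathcal H$, put $\tilde\kappa=\sum_s\kappa_s'\otimes\kappa_s''\ge0$ and $Q=P_L\otimes P_R$.

By Theorem 2.2, $\langle\Omega,\Theta(\cdot)\Omega\rangle$ is a state of $\mathcal M_L\otimes_{\min}\mathcal M_R$. Its value is $1$ on $Q$ and $\sigma(\kappa)=0$ on $Q\tilde\kappa Q$. The inequality $Q\tilde\kappa Q\ge\epsilon Q$ is therefore false. Hence some unit vector in $P_L\mathcal H\otimes P_R\mathcal H$ has $\tilde\kappa$-expectation less than $\epsilon$, and we may take it to be a finite sum of elementary tensors.

By Lemma 2.1, $P_L\mathcal H\subseteq\ker H(J_L)$ and $P_R\mathcal H\subseteq\ker H(J_R)$. Approximate the tensor factors by vectors of $\mathcal D$ in the respective graph norms, and normalize. This gives finitely many $a_i,b_i\in\mathcal A_{\rm loc}$ such that $\zeta=\sum_ia_i\Omega\otimes b_i\Omega$ is a unit vector and
$$
\big\langle\zeta,\big(H(J_L)\otimes1+1\otimes H(J_R)+\tilde\kappa\big)\zeta\big\rangle<\epsilon.\tag{5.2}
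$$

We now replace the two copies of the chain by two distant parts of a single copy. Put
$$
X_n=\sum_i\tau^n(a_i)b_i,\qquad N_n=\sigma(X_n^*X_n),\qquad E_n=\sigma(X_n^*H_nX_n).
$$
The ring Hamiltonian is
$$
H_n=\sum_{j=0}^{n-r}h_j+\sum_s\tau^n(\kappa_s')\kappa_s''.
$$
Let $H'$ be the sum of the finitely many $h_j$, $j\in J_L$, whose supports meet the support of some $a_i$. Define $H''$ similarly from $J_R$ and the $b_i$. Terms $h_j$ whose supports miss those of all the $\tau^n(a_i)$ and $b_i$ annihilate $X_n\Omega$. For large $n$, therefore,
$$
E_n=\sum_{i,k}\sigma\Big(\tau^n(a_i^*H'a_k)\,b_i^*b_k+\tau^n(a_i^*a_k)\,b_i^*H''b_k+\sum_s\tau^n(a_i^*\kappa_s'a_k)\,b_i^*\kappa_s''b_k\Big).
$$
By (E), $E_n$ converges in Cesàro mean to the left side of (5.2). In the same way, $N_n$ converges in Cesàro mean to $\|\zeta\|^2=1$. If $\sigma$ is a factor state, both are ordinary limits by (F). The set
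$$
\mathcal N=\Big\{n\ge r:\ N_n-\frac{E_n}{2\epsilon}>\frac12\Big\}
$$
is thus infinite, and contains all large $n$ in the factor case.

For $n\in\mathcal N$, let $\varphi_n$ be the restriction of $\sigma(X_n^*\cdot X_n)/N_n$ to $\mathcal A_{[1,n]}$. Then $N_n>1/2$ and $\varphi_n(H_n)<2\epsilon$. The $X_n$ are uniformly bounded, and $\|[\bar y_n,X_n]\|=O(1/n)$. By (E), $(\bar y_n-\sigma(y))X_n\Omega\to0$, which gives (5.1). ∎

For the rest of this section we assume (1.3).

**Corollary 5.2.** *In Lemma 5.1, the states may be chosen so that $\varphi_n(G_n)=1$.*

*Proof.* The states of Lemma 5.1 satisfy $\varphi_n(1-G_n)<2\epsilon/\gamma$ for large $n$. For small $\epsilon$, replace $\varphi_n$ by $\varphi_n(G_n\cdot G_n)/\varphi_n(G_n)$. This changes it in norm by at most $2(2\epsilon/\gamma)^{1/2}$.

Now let $\epsilon\to0$ and use a diagonal argument, which is possible because $\mathcal A_{\rm loc}$ has countable dimension. In the factor case we keep all large $n$ and let $\epsilon$ decrease sufficiently slowly with $n$. ∎

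**Lemma 5.3.** *Every ergodic frustration-free state $\sigma$ is a finite convex combination of periodic gapped frustration-free states.*

*Proof.* Average the states of Corollary 5.2 over the rotations of the ring, and let $\rho_n$ be the resulting density matrices. They are supported in $\ker H_n$. We regard a local $a$ as an operator on each sufficiently large ring by reading its sites modulo $n$. By (5.1), $\operatorname{tr}(\rho_na)\to\sigma(a)$ along $\mathcal N$.

With $\|\cdot\|_2$ the Hilbert–Schmidt norm, (1.3) gives
$$
\operatorname{tr}(\rho_na^*H_na)\ge\gamma\big(\operatorname{tr}(\rho_na^*a)-\|G_na\rho_n^{1/2}\|_2^2\big).
$$
Only the terms of $H_n$ meeting the support of $a$ contribute on the left.

Embed $\ker H_n$ isometrically in $\mathbb C^q$, so that $G_na\rho_n^{1/2}\in M_q$. Along a subsequence these matrices converge for every local $a$. The limit is linear in $a$ and has Hilbert–Schmidt norm at most $\sigma(a^*a)^{1/2}$. It therefore equals $Ta\Omega$ for a contraction $T:\mathcal H\to M_q$ defined on the GNS space of $\sigma$.

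Put $H=H(\mathbb Z)$. We obtain
$$
\langle\xi,H\xi\rangle\ge\gamma\big(\|\xi\|^2-\|T\xi\|_2^2\big)
$$
on the core $\mathcal D$, and hence on the domain of $H$. Thus $T$ is injective on the spectral subspace of $H$ for $[0,\gamma)$, which has dimension at most $q^2$. In particular, $\ker H$ is finite dimensional, and $H\ge\gamma'$ on its orthogonal complement for some $\gamma'>0$.

By Lemma 2.1, $\pi(\mathcal A)'\Omega\subseteq\ker H$. As $\Omega$ is separating for the commutant, $\pi(\mathcal A)'$ is finite dimensional. Conjugation by $U$ permutes its minimal central projections, so some $U^p$ commutes with all of them.

Let $z$ be one of these projections. The normalized vector $z\Omega$ defines a $\tau^p$-invariant frustration-free factor state $\sigma_z$, with GNS space $z\mathcal H$. The state $\sigma$ is a convex combination of the $\sigma_z$.

By Lemma 2.1, $\ker H$ is invariant under $z$ and under $U^p$. The part of $z\ker H$ orthogonal to $z\Omega$ is a finite dimensional space on which $U^p$ is unitary. By (F), applied to $\tau^p$, the powers of $U^p$ tend to zero there. So this space is zero, and $z\ker H=\mathbb Cz\Omega$.

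Apply the spectral bound for $H$ to the vectors $az\Omega$, $a\in\mathcal A_{\rm loc}$, using the second assertion of Lemma 2.1. This gives (1.1) for $\sigma_z$, with constant $\gamma'$. ∎

We may regroup the chain into blocks of $p$ sites, with shift $\tau^p$ and interaction $h_0+\dots+h_{p-1}$. This does not change which states are frustration-free or gapped. The Hamiltonian on a ring of $k$ blocks is $H_{kp}$, so (1.3) is preserved as well.

**Lemma 5.4.** *There are at most $q$ periodic gapped frustration-free states.*

*Proof.* Let $\omega_1,\dots,\omega_m$ be distinct such states. After regrouping we may assume that they are invariant. They are pure by Lemma 3.1. Corollary 5.2 therefore provides, for all large $n$ and each $l$, a state $\varphi_n^l$ supported in $\ker H_n$ and satisfying (5.1) for $\omega_l$.

Choose a self-adjoint local $y$ for which the $\omega_l(y)$ are distinct. Choose continuous functions $\phi_l\ge0$ with $\sum_l\phi_l\le1$ and $\phi_l(\omega_l(y))=1$. The density matrix of $\varphi_n^l$ is at most $G_n$. Hence
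$$
q\ge\operatorname{tr}G_n\ge\sum_l\operatorname{tr}\big(G_n\phi_l(\bar y_n)\big)\ge\sum_l\varphi_n^l\big(\phi_l(\bar y_n)\big)\longrightarrow m.\qquad∎
$$

*Proof of Theorem 1.2.* A limit point of the states with density $G_n/\operatorname{tr}G_n$ is invariant and frustration-free, so an ergodic frustration-free state exists. By Lemmas 5.3 and 5.4, the periodic gapped frustration-free states form a list $\omega_1,\dots,\omega_m$ with $1\le m\le q$.

Let $p$ be a common period. Since $\tau$ permutes the list, we may take $p=1$ when $q=1$.

Regroup the chain into blocks of $p$ sites. By Lemma 5.3 for the regrouped chain, every $\tau^p$-invariant frustration-free state lies in the convex hull of the list. By Proposition 4.4, some $\omega_i$ has a finite dimensional Schmidt space. Lemma 4.2 now gives (1.4), with $B_I$ the entrywise complex conjugate of $V_I$. ∎

## 6. A Gapped State With Infinite Schmidt Rank

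We now prove Theorem 1.3. The state will be a dilute gas of droplets. A droplet can grow by one site only after a marker has travelled across it and back. Each step of the marker costs a fixed factor, so a droplet of length $\ell$ has weight exponentially small in $\ell^2$. This quadratic exponent is what produces unbounded Schmidt rank.

The marker is a clock in the sense of Feynman and Kitaev [KSV], and the Hamiltonian is the symmetrized generator of a reversible Markov chain.

Use the five letters $0,\mathsf a,\mathsf b,\lhd,\rhd$. The *allowed pairs* of neighboring letters are
$$
00,\quad0\mathsf a,\quad0X,\quad\mathsf{aa},\quad\mathsf aX,\quad X\mathsf b,\quad X0,\quad\mathsf{bb},\quad\mathsf b0,\qquad X\in\{\lhd,\rhd\}.
$$
There are five *moves* $u\to v$:
$$
000\to0{\lhd}0,\qquad0{\lhd}\to0{\rhd},\qquad{\rhd}\mathsf b\to\mathsf a{\rhd},\qquad{\rhd}00\to\mathsf a{\lhd}0,\qquad\mathsf a{\lhd}\to{\lhd}\mathsf b.\tag{6.1}
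$$
Put $t=1/25$, and let
$$
h=\sum_{\text{forbidden pairs }w}|w\rangle\langle w|+\sum_{u\to v}\big(|v\rangle-\sqrt t\,|u\rangle\big)\big(\langle v|-\sqrt t\,\langle u|\big).\tag{6.2}
$$
Here the two-site terms act on sites $1,2$, and the three-site terms on sites $1,2,3$.

A word on the ring $\mathbb Z_n$ is *legal* if all its neighboring pairs are allowed. The only legal words without a $0$ are $\mathsf a^n$ and $\mathsf b^n$. In every other legal word, each maximal run of nonzero letters is a *droplet* $\mathsf a^iX\mathsf b^j$, with $i,j\ge0$ and $X\in\{\lhd,\rhd\}$.

Number the droplets $1,2,3,\dots$ by increasing length, listing the $2\ell$ droplets of length $\ell$ in the order
$$
\mathsf a^{\ell-1}{\lhd},\quad\mathsf a^{\ell-2}{\lhd}\mathsf b,\quad\dots,\quad{\lhd}\mathsf b^{\ell-1},\quad{\rhd}\mathsf b^{\ell-1},\quad\mathsf a{\rhd}\mathsf b^{\ell-2},\quad\dots,\quad\mathsf a^{\ell-1}{\rhd}.
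$$
The last of these has number $\ell(\ell+1)$.

The *footprint* of a droplet on the ring consists of its sites together with the site of the following $0$. Let $w(i)$ be the size of the footprint of droplet number $i$, and put $w(0)=0$. Since $w(i)\le i+1$,
$$
\sum_{i\ge1}t^iw(i)^2\le\frac{1+t}{(1-t)^3}-1<\frac14.\tag{6.3}
$$

Encode a legal word containing a $0$ by $k=(k_x)_{x\in\mathbb Z_n}$. Here $k_x$ is the number of the droplet whose left end is at $x$, and $k_x=0$ if there is none. The set $\mathcal C_n$ of these configurations is described by requiring the footprints to have size at most $n$ and to be pairwise disjoint. It is closed under decreasing any coordinate.

Inspection of (6.1) shows that the moves applicable to $k\in\mathcal C_n$ are exactly the steps $k\to k+\delta_x$ with $k+\delta_x\in\mathcal C_n$, each occurring once. The reversed moves are exactly the steps $k\to k-\delta_x$ with $k_x\ge1$. No move or reversed move applies to $\mathsf a^n$ or $\mathsf b^n$.

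It follows that $H_n$ leaves invariant the span of the illegal words, and that $H_n\ge1$ there. It annihilates $|\mathsf a^n\rangle$ and $|\mathsf b^n\rangle$. It remains to study $H_n$ on the span of $\mathcal C_n$.

Let $\mu$ be the probability measure on $\mathcal C_n$ proportional to $t^{\sum_xk_x}$. For a function $f$ on $\mathcal C_n$, put $\xi_f=\sum_k\mu(k)^{1/2}f(k)|k\rangle$. By (6.2),
$$
\langle\xi_f,H_n\xi_f\rangle=\sum_x\ \sum_{k:\,k_x\ge1}\mu(k)\,|f(k)-f(k-\delta_x)|^2.\tag{6.4}
$$
In particular, the unit vector $\Omega_n=\xi_1$ is in $\ker H_n$. Let $\mathsf E_x$ denote conditional expectation in $L^2(\mu)$ given all coordinates other than $k_x$.

**Lemma 6.1.** *For every $f$,*
$$
\langle\xi_f,H_n\xi_f\rangle\ge\frac{16}{25}\sum_x\langle f,(1-\mathsf E_x)f\rangle_\mu.
$$

*Proof.* Fix $x$ and the other coordinates. Then $k_x$ ranges over an interval $\{0,\dots,M\}$, with weights proportional to $t^j$. Regard $f$ as a function on this interval, and put $g(j)=t^{j/2}(f(j)-f(0))$. For $j\ge1$,
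$$
g(j)=\sqrt t\,g(j-1)+t^{j/2}\big(f(j)-f(j-1)\big).
$$
The triangle inequality in $\ell^2$ gives
$$
(1-\sqrt t)^2\sum_jt^j|f(j)-f(0)|^2\le\sum_{j\ge1}t^j|f(j)-f(j-1)|^2.
$$
The left side can only decrease if $f(0)$ is replaced by the weighted mean of $f$. Average over the other coordinates, sum over $x$, and use (6.4). ∎

The next lemma is a path coupling argument in the sense of [BD], with droplets weighted by their size as in the polymer dynamics of [CGG].

**Lemma 6.2.** *On the orthogonal complement of the constants in $L^2(\mu)$, we have $\sum_x(1-\mathsf E_x)\ge\frac12$.*

*Proof.* Let $|f|$ be the least constant such that
$$
|f(k')-f(k)|\le|f|\,w(m)
$$
whenever $k\in\mathcal C_n$, $k_x=0$ and $k'=k+m\delta_x\in\mathcal C_n$. This seminorm vanishes only on constants.

Suppose $|f|\le1$, and fix such $k,k',x,m$ with $m\ge1$. Clearly $\mathsf E_xf(k')=\mathsf E_xf(k)$.

Let $y\ne x$. Write $k^j$ and $k'^j$ for the results of setting the $y$-coordinate equal to $j$. They lie in $\mathcal C_n$ for $j\le M$ and $j\le M'$, respectively, where $M'\le M$. Let $\nu$ and $\nu'$ be the corresponding conditional laws of $j$. Since $\nu'$ is $\nu$ conditioned on $j\le M'$,
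$$
\begin{aligned}
\mathsf E_yf(k')-\mathsf E_yf(k)={}&\sum_{j\le M'}\nu'(j)\big(f(k'^j)-f(k^j)\big)\\
&+\sum_{M'<i\le M}\nu(i)\sum_{j\le M'}\nu'(j)\big(f(k^j)-f(k^i)\big).
\end{aligned}
$$
The first sum has modulus at most $w(m)$. For the second, we have $\nu(i)\le t^i$ and $|f(k^j)-f(k^i)|\le w(j)+w(i)$. By (6.3), $\sum_j\nu'(j)w(j)\le1\le w(i)$. The second sum therefore has modulus at most
$$
2\sum_{M'<i\le M}t^iw(i).
$$

If $M'<i\le M$, the footprint of droplet $i$ at $y$ meets the footprint of droplet $m$ at $x$. For a given $i$, this happens for at most $w(i)+w(m)-1\le w(i)w(m)$ values of $y$. Summing over $y$ and using (6.3), we get
$$
\sum_y|\mathsf E_yf(k')-\mathsf E_yf(k)|\le(n-1)w(m)+2w(m)\sum_it^iw(i)^2\le\Big(n-\frac12\Big)w(m).
$$
Hence $|\sum_y\mathsf E_yf|\le(n-\frac12)|f|$ for all $f$. Apply this to the nonconstant eigenfunctions of the self-adjoint operator $\sum_y\mathsf E_y$. ∎

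*Proof of Theorem 1.3.* By Lemmas 6.1 and 6.2 and the discussion preceding them, $\ker H_n$ is spanned by the orthonormal vectors $|\mathsf a^n\rangle$, $|\mathsf b^n\rangle$ and $\Omega_n$, and $H_n\ge\frac8{25}(1-G_n)$.

For $1\le i,j\le m$, consider the word which has the droplet $\mathsf a^{i+j-1}{\rhd}$ on $[1-i,j]$ and zeros elsewhere. Its coefficient in $\Omega_n$ is proportional to
$$
t^{(i+j)(i+j+1)/2}=t^{i(i+1)/2}\;t^{ij}\;t^{j(j+1)/2}.\tag{6.5}
$$
The matrix $[t^{ij}]_{i,j=1}^m$ is invertible by Vandermonde's formula. Taking $m=\lfloor n/2\rfloor-1$ gives the stated bound on the Schmidt rank.

Let $\omega$ be a limit point of the states $\Omega_n$, with sites read modulo $n$. It is invariant and frustration-free. For local $x$, the vector $x^*|\mathsf a^n\rangle$ is a combination of boundedly many words, each containing a run of $n-O(1)$ letters $\mathsf a$. The coefficients of such words in $\Omega_n$ tend to zero, and the same holds for $\mathsf b$. Hence
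$$
\|G_nx\Omega_n\|^2=|\langle\Omega_n,x\Omega_n\rangle|^2+o(1).
$$
Apply the gap inequality to $x\Omega_n$ and pass to the limit. This gives (1.1) for $\omega$, with $\gamma=8/25$.

Finally, fix $m$, and let $Z$ be the projection onto the letter $0$ at both sites $-m$ and $m+1$. Since $\mu(k_x=i)\le t^i$, a given site is covered by a droplet with probability at most $\sum_it^iw(i)<1/4$. Thus $\|Z\Omega_n\|^2\ge1/2$.

For large $n$, the vector $Z\Omega_n$ is the tensor product of a unit vector $\chi_m$ on $[1-m,m]$ and a vector on the remaining sites. The vector $\chi_m$ does not depend on $n$, and its coefficients include those in (6.5) up to normalization. Its Schmidt rank at the cut between $0$ and $1$ is therefore at least $m$.

On $\mathcal A_{[1-m,m]}$ we obtain
$$
\omega\ge\tfrac12\langle\chi_m,\cdot\,\chi_m\rangle.
$$
The density matrix of $\omega$ on $[1,m]$ consequently has rank at least $m$. For a state of the form (1.2), that density matrix is a Gram matrix of elements of $M_D$, and has rank at most $D^2$. Since $m$ is arbitrary, $\omega$ is not a matrix product state. ∎

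**Remark 6.3.** The proof of Theorem 1.1 is a compactness argument and gives no bound on the bond dimension. We also do not know whether a gapped frustration-free chain with unbounded degeneracy on rings must have at least one matrix product ground state.
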